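\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Ein}{\mathbb E_{\rm in}}
\newcommand{\Eout}{\mathbb E_{\rm out}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The Payne--P\'olya--Weinberger Conjecture for\\ Sums of Eigenvalues in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The lowest Dirichlet eigenvalue of a domain in $\R^n$ limits the size of the eigenvalues above it. The summation conjecture of Payne, P\'olya and Weinberger asserts that $(\lambda_2+\dots+\lambda_{n+1})/\lambda_1$ is largest for a ball. We prove this in all sufficiently high dimensions, for every bounded domain and in the presence of any bounded nonnegative potential. We show that the ball is the only maximizer and obtain a remainder term that measures the splitting of $\lambda_2,\dots,\lambda_{n+1}$. The proof uses the Lagrange multiplier of an extremal problem for potentials. The multiplier is computed for a ball whose real dimension is determined by the spectrum, and is then transplanted to an ellipsoid.
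\end{abstract}
\maketitle

\section{Introduction}
Ratios of eigenvalues do not depend on the size of a vibrating body, and they obey bounds that do not depend on its shape either. The best constants in these bounds are known in only a few cases. In this paper, we study the sum of the first $n$ excited eigenvalues in dimension $n$, measured against the ground state.

We call a pair $(\Omega,V)$ \emph{admissible} if $\Omega\subset\R^n$ is bounded, open and connected, and $0\le V\in L^\infty(\Omega)$. The operator
\[ H_V=-\Delta+V \]
with Dirichlet conditions has eigenvalues $0<\lambda_1<\lambda_2\le\cdots$ and real orthonormal eigenfunctions $u_1,u_2,\dots$. We define the \emph{relative gaps} and their sum,
\[ \gamma_i=\frac{\lambda_{i+1}-\lambda_1}{\lambda_1}\quad(1\le i\le n),\qquad S=\sum_{i=1}^n\gamma_i . \]
Let $j_\nu$ be the first positive zero of the Bessel function $J_\nu$. For real $N\ge2$, set
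\[ S^\star(N)=N\Big(\frac{j_{N/2}^2}{j_{N/2-1}^2}-1\Big). \]
A ball in $\R^n$ with $V=0$ has $S=S^\star(n)$. The \emph{summation conjecture}, posed for $n=2$ in \cite{PPW} and discussed for general $n$ in \cite{AB93,Ash99}, states that $S\le S^\star(n)$ for every domain when $V=0$.

\begin{thm}\label{t:main}
There are absolute constants $n_0$ and $c>0$ such that, for $n\ge n_0$, every admissible pair satisfies
\begin{equation}\label{e:main}
S+c\,n^{1/3}\sum_{i=1}^n\Big(\gamma_i-\frac Sn\Big)^2\le S^\star(n).
\end{equation}
In particular,
\begin{equation}\label{e:ppw}
\frac{\lambda_2+\dots+\lambda_{n+1}}{\lambda_1}\le n\,\frac{j_{n/2}^2}{j_{n/2-1}^2}.
\end{equation}
Equality holds in \eqref{e:ppw} if and only if $\Omega$ is a ball up to a set of capacity zero and $V=0$ almost everywhere.
\end{thm}

This settles the conjecture in all but finitely many dimensions. We have not computed $n_0$, and we make no claim for $n<n_0$.

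\subsection*{Overview}
Our starting point is the approach of Kao and Osting \cite{KO}, who treat an eigenvalue ratio as a function of a potential subject to pointwise bounds. If $\psi_\alpha,\psi_\beta$ are normalized eigenfunctions for the eigenvalues $\alpha<\beta$, their optimality conditions \cite[Theorem 2.3 and \S4.2]{KO} identify the multiplier of the constraint $V\ge0$ as a multiple of $\psi_\alpha^2/\alpha-\psi_\beta^2/\beta$. For the radial profiles of a ball, this is $k\psi_\alpha^2/\alpha$ with an explicit function $k\ge0$. We use $k$ as a dual variable for all admissible pairs: when the equation for $u_1$ is tested against $ku_1$, the unknown potential enters with a favorable sign.

With radial $k$, this bounds only an average of the $\gamma_i$ whose weights depend on the domain. To reach the sum, we let the gaps determine the geometry. Apart from a truncation of very small gaps, we take numbers $d_i$ proportional to $\gamma_i$, normalized so that
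\[ \sum_i d_i=\sum_i d_i^3=:N . \]
Then $N\le n$, with equality only when the gaps are equal. We take the multiplier of the ball of dimension $N$ and evaluate it at $r=(\sum_i d_i^2x_i^2)^{1/2}$. This bounds the sum by $S^\star(N)+Cn^{-2}(n-N)$; see Proposition \ref{p:comp}. Since $S^\star(n)-S^\star(N)\ge cn^{-5/3}(n-N)$, the theorem follows for large $n$.

\subsection*{Related work}
In \cite{PPW}, it is shown that $(\lambda_2+\lambda_3)/\lambda_1\le6$ in the plane, while the disk gives about $5.077$. The constant was lowered in \cite{Brands,HP,Marc,CZ}. In dimension $n$, one has $S\le4$, with refinements in \cite{AB93,CQ}. None of these bounds is attained by the ball, for which $4-S^\star(n)$ is of order $n^{-2/3}$. The conjecture is listed as open in \cite{MSZ}.

In \cite{AB92}, Ashbaugh and Benguria prove the sharp bound $\gamma_1\le S^\star(n)/n$ for the smallest gap. The Bessel quotient $g$ used below is theirs. Our choice of coordinates is a version of Weinberger's centering argument \cite{Wein} combined with the choice of axes in \cite{AB93}.

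The closest result is that of Li, Tang and Zhang \cite{LTZ}, who prove in every dimension that the \emph{harmonic} mean of $\gamma_1,\dots,\gamma_n$ is at most $S^\star(n)/n$. For $n\ge n_0$, Theorem \ref{t:main} replaces it by the arithmetic mean. The weight $k=1-g^2$ occurs in an energy identity of Song and Zhang \cite{SZ}, which extends a radial estimate from \cite{LTZ}. That identity is used in \cite{SZ} for $\lambda_5/\lambda_4$, and by Huang, Song, Zhou and Zou \cite{HSZZ} for all consecutive ratios in the plane. The case $d_1=\dots=d_n=1$ of Lemma \ref{l:basic} is essentially their identity. The choice of the dimension $N$ and the anisotropic estimates are the new parts of our argument.

\subsection*{Outline}
Section \ref{s:rad} treats the radial problem in real dimension. In Section \ref{s:frame}, we choose the dimension and the coordinates. Section \ref{s:comp} contains the comparison argument and the proof of Theorem \ref{t:main}, and Section \ref{s:disc} a short discussion. The asymptotics of Bessel zeros are derived in Appendix \ref{s:app}. Throughout, $c$ and $C$ are positive absolute constants that may change from line to line, and $n$ and $N$ are sufficiently large.

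\section{The radial problem}\label{s:rad}
For a large real number $N$, let
\[ \nu=\frac N2-1,\quad \alpha=j_\nu^2,\quad\beta=j_{\nu+1}^2,\quad\delta=\beta-\alpha,\quad b=\delta-N+1,\quad M=N^{2/3}. \]
Thus $S^\star(N)=N\delta/\alpha$. The following lemma is proved in Appendix \ref{s:app}.

\begin{lem}\label{l:zeros}
There is a constant $a>0$ such that, as $N\to\infty$,
\[ \alpha=\nu^2+2a\nu^{4/3}+O(\nu^{2/3}),\qquad \delta=2\nu+\tfrac{8a}3\nu^{1/3}+O(1),\qquad \frac{dS^\star}{dN}=\tfrac{8a}9\nu^{-5/3}+O(\nu^{-2}). \]
In particular, $S^\star(N)\to4$ and $cN^{1/3}\le b\le CN^{1/3}$.
\end{lem}

\subsection{The multiplier}
For $0<r\le1$, let $y=J_\nu(\sqrt\alpha\,r)$ and $z=J_{\nu+1}(\sqrt\beta\,r)$. Both have a simple zero at $r=1$. Let $g$ be the multiple of $z/y$ with $g(1)=1$, and put $g=1$ for $r>1$. Define
\[ f=g/r,\qquad k=1-g^2,\qquad \kappa=k/r^2 . \]
The function $f$ is positive and Lipschitz on $[0,\infty)$.

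\begin{rem}
If $\psi_\alpha\propto r^{-\nu}y$ and $\psi_\beta\propto r^{-\nu}z$ are normalized in $L^2(r^{N-1}dr)$, then $\psi_\alpha'(1)^2=2\alpha$ and $\psi_\beta'(1)^2=2\beta$. Hence $k\psi_\alpha^2/\alpha=\psi_\alpha^2/\alpha-\psi_\beta^2/\beta$, the multiplier described in the Overview.
\end{rem}

We write $\dot\phi=r\phi'(r)$. We also use the variable $t=M\log(1/r)$ for $r\le1$, so that $\dot\phi=-M\phi_t$ there, and we set $t=0$ for $r>1$. Bessel's equation gives
\begin{equation}\label{e:ode}
y_{tt}=qy,\qquad z_{tt}=(q+p/N)z,\qquad (y^2g_t)_t=N^{-1}p\,y^2g,
\end{equation}
where
\[ q=M^{-2}(\nu^2-\alpha r^2),\qquad p=N^{-1/3}(N-1-\delta r^2). \]
By Lemma \ref{l:zeros}, $0\le p_t,q_t\le C$, and the values of $p$ and $q$ at $t=0$ have finite negative limits as $N\to\infty$. Moreover $q_t\to1/2$ locally uniformly in $t$.

\begin{lem}\label{l:rad}
Let $\rho=y_t/y$ and $w=-g_t/g$. For all $t>0$,
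\begin{gather*}
\rho\ge-\nu/M,\qquad |\rho|\le C(t^{-1}+t),\qquad 0<w\le Ct/N,\qquad |w_t|\le C(1+t)^2/N,\\
c\min(t,1)^2\le Nk\le Ct^2 .
\end{gather*}
\end{lem}

\begin{proof}
The coefficients in \eqref{e:ode} are bounded on $[0,1]$, uniformly in $N$. Hence there is an absolute $t_0\in(0,1]$ such that, on $[0,t_0]$, we have $p\le-c$ and both $y_t$ and $z_t$ lie within a factor $2$ of their values at $t=0$. In particular, $0<\rho\le4/t$ on $(0,t_0]$.

The product formula for $J_\nu$, with positive zeros $j_{\nu,l}$, gives
\[ M\rho=-\nu+\sum_{l\ge1}\frac{2\alpha r^2}{j_{\nu,l}^2-\alpha r^2}. \]
So $\rho$ decreases in $t$ to the limit $-\nu/M$, and $\rho\le4/\min(t,t_0)$. Next, $\rho_t=q-\rho^2$. If $\rho(t)<-2$ and $\rho(t)^2\ge2q(t+1)$, then $\rho_t\le-\rho^2/2$ on $[t,t+1]$. This forces $\rho$ to blow up in that interval, which is impossible. Hence $\rho\ge-C(1+t)$, and the bounds on $\rho$ follow.

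Monotonicity of $\rho$ also gives $\rho^2\ge q$. There is an absolute $t_1$ with $q\ge1$ on $[t_1,\infty)$. Since $\rho$ has a negative limit, $\rho\le-1$ there. Therefore
\begin{equation}\label{e:decay}
y(t')\le Ce^{-(t'-t)}y(t)\qquad\text{for } t_0\le t\le t'.
\end{equation}

The function $y^2g_t$ is a multiple of $yz_t-zy_t$, so it vanishes at $t=0$ and at infinity. By \eqref{e:ode},
\[ Nw\,y^2g=-\int_0^tp\,y^2g\,dt'=\int_t^\infty p\,y^2g\,dt'. \]
As $p$ changes sign once, from negative to positive, $w>0$. On $[0,t_0]$, the function $y^2g\propto yz$ is comparable to a fixed multiple of $t^2$, so the first integral gives $ct\le Nw\le Ct$. For $t\ge t_0$, the second integral, \eqref{e:decay} and the monotonicity of $g$ give $Nw\le C(1+t)\le Ct$. The remaining bounds follow from
\[ w_t=w^2-2\rho w-p/N,\qquad k=1-\exp\Big(-2\int_0^tw\,dt'\Big). \qedhere\]
\end{proof}

\subsection{The adjoint equation}
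For $r>0$, define
\[ \omega=2f\dot f+\dot f^2,\qquad B=Nf^2+\omega-\delta g^2 . \]
Both are continuous, because $g'(1)=0$, and
\begin{equation}\label{e:out}
\omega=-r^{-2},\qquad B=(N-1)r^{-2}-\delta\le B(1)=-b\qquad\text{for } r\ge1 .
\end{equation}
For $0<r<1$, define
\[ \psi=M\rho-1,\qquad h=\kappa\psi-\frac{\dot k}{2r^2},\qquad P=\dot h-\kappa\psi^2 . \]
At $r=1$, $\kappa$ has a double zero and $\psi$ a simple pole. So $h$ and $P$ are smooth on $(0,1]$, and $h(1)=0$. Since $\dot k\le0$ and $\psi+1\ge-\nu$,
\begin{equation}\label{e:h}
\dot\kappa-2\psi\kappa=-2(h+\kappa),\qquad h+\kappa\ge-\tfrac N2\kappa .
\end{equation}

\begin{lem}\label{l:adj}
For $0<r\le1$, we have $B=P+\kappa(N^2/4-N)-\alpha k$. In particular, $P(1)=-b$.
\end{lem}

\begin{proof}
Let $\sigma=\psi+1=-\dot y/y$. By \eqref{e:ode},
\[ \dot\psi=\sigma^2-\nu^2+\alpha r^2,\qquad \ddot g-2\sigma\dot g=(N-1-\delta r^2)g . \]
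The first equation gives $r^2P=\sigma\dot k-\frac12\ddot k-k(\nu^2-1-\alpha r^2)$. The second gives $\sigma\dot k-\frac12\ddot k=\dot g^2+(N-1-\delta r^2)g^2=r^2B$. Finally, $\nu^2-1=N^2/4-N$.
\end{proof}

We write $\Phi\preceq\Psi$ if $|\Phi|\le C(1+t)^Ce^{Ct/M}\Psi$ pointwise. For large $N$, this implies $|\Phi|\le Ce^t\Psi$. On $r<1$, we have $f=ge^{t/M}$, $\dot f=(Mw-1)f$, $k_t=2wg^2$, and
\[ \omega=f^2(M^2w^2-1),\qquad P=f^2(M^2w^2+N^{1/3}p)-\kappa(M^2q-1). \]
Lemma \ref{l:rad} therefore yields, on $r<1$,
\begin{equation}\label{e:sizes}
f,\ \dot f,\ \omega,\ \omega_t,\ N\kappa,\ Nk_t\preceq1,\qquad P_t\preceq N^{1/3},\qquad \min(t,1)\,\psi\preceq M,\qquad \frac{\min(t,1)^2}{\kappa}\preceq N .
\end{equation}
On $r>1$, the functions $f,\dot f,\omega$ are bounded by $1$.

\section{Choice of the dimension and the coordinates}\label{s:frame}
Fix an admissible pair. Let $u=u_1>0$, extended by zero to $\R^n$. It is a bounded function in $H^1(\R^n)$. We write $\E[F]=\int Fu^2\,dx$. For Lipschitz $F$, testing the equation for $u$ against $F^2u$ gives
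\begin{equation}\label{e:gs}
\int|\nabla(Fu)|^2+(V-\lambda_1)F^2u^2\,dx=\E|\nabla F|^2 .
\end{equation}

\subsection{Orthogonality}
\begin{lem}\label{l:orth}
Let $F>0$ be continuous on $\R^n$ and even in each coordinate. After a rigid motion of $(\Omega,V)$,
\[ \int x_iF\,u\,u_l\,dx=0\qquad\text{for } 1\le l\le i\le n . \]
\end{lem}

\begin{proof}
For $(Q,v)\in O(n)\times\R^n$ and $l\le i$, put
\[ \Psi_{il}(Q,v)=\int(Qx-v)_i\,F(Qx-v)\,u\,u_l\,dx . \]
The group $\{\pm1\}^n$ acts freely on $O(n)\times\R^n$. Its $i$th generator changes the signs of $v_i$ and of the $i$th row of $Q$, and so changes the sign of exactly the components $\Psi_{il}$, $l\le i$. Thus $\Psi$ is a section of a vector bundle over the quotient manifold. The rank and the dimension both equal $n(n+1)/2$.

Deform $F$ linearly to $1$. The equations $\Psi_{i1}=0$ force $|v_i|\le\sup_\Omega|x|$, so the zeros stay in a fixed compact set. For $F=1$, we have $\Psi_{i1}=(Q\,\E[x]-v)_i$ and $\Psi_{il}=(Qm_l)_i$ for $l\ge2$, where $m_l=\int x\,uu_l\,dx$. Now deform each $m_l$ to the $(l-1)$st standard basis vector. The final equations say that $v=Q\,\E[x]$ and that $Q$ is upper triangular, hence diagonal. They have exactly one solution in the quotient. It is nondegenerate, since an antisymmetric matrix is determined by its entries below the diagonal. By homotopy invariance of the number of zeros modulo $2$, the original section has a zero.
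\end{proof}

\subsection{The effective dimension}
We first recall two known bounds.

\begin{lem}\label{l:cap}
We have $S\le4$ and $\gamma_n\le8/n+16/n^2$.
\end{lem}

\begin{proof}
Apply Lemma \ref{l:orth} with $F=1$. By \eqref{e:gs}, $\gamma_i\lambda_1\|x_iu\|^2\le1$. Also $1=-2\int x_iu\,\partial_iu\le2\|x_iu\|\|\partial_iu\|$. Hence $\gamma_i\lambda_1\le4\|\partial_iu\|^2$, and summing gives $S\le4$, as in \cite{AB93}. Yang's inequality, valid for $V\ge0$ \cite{Ash02}, states that $\lambda_{m+1}\le(1+\frac4n)\frac1m\sum_{i\le m}\lambda_i$ for all $m\geq 1$. With $m=n$ and $S\le4$, it gives $\lambda_{n+1}\le(1+\frac4n)^2\lambda_1$.
\end{proof}

From now until the proof of Theorem \ref{t:main}, assume that $S\ge3$. Define
\[ I=\{i:\gamma_i\ge n^{-11/6}\},\qquad S_I=\sum_{i\in I}\gamma_i,\qquad \gamma_*=\Big(\frac1{S_I}\sum_{i\in I}\gamma_i^3\Big)^{1/2}. \]
Let $d_i=\gamma_i/\gamma_*$ for $i\in I$, and $d_i=0$ otherwise. The \emph{effective dimension} is
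\[ N=\sum_id_i=\sum_id_i^3 . \]
We also put $\eta_i=d_i-1$ and $\eps=(n-N)/n$.

\begin{lem}\label{l:dim}
We have $2/n\le\gamma_*\le9/n$, $\ n/3\le N\le|I|$, and
\[ \tfrac19n^{-5/6}\le d_i\le3\quad(i\in I),\qquad \sum_{i=1}^n\eta_i^2\le n-N . \]
\end{lem}

\begin{proof}
Since $S_I\ge3-n^{-5/6}$, H\"older's inequality and Lemma \ref{l:cap} give
\[ S_I/n\le\gamma_*\le\gamma_n\le\min(3S_I,9)/n . \]
This proves the bounds on $\gamma_*$ and $d_i$, and $N=S_I/\gamma_*\ge n/3$. Next,
\[ 2\sum_i\eta_i^2\le\sum_i(d_i-1)^2(d_i+2)=\sum_i(d_i^3-3d_i+2)=2(n-N). \]
As $\eta_i^2=1$ for $i\notin I$, we also get $n-|I|\le n-N$.
\end{proof}

We use the functions of Section \ref{s:rad} with this $N$. Rescale $(\Omega,V)$ so that $\lambda_1=\alpha$, and set $\delta'=\gamma_*\alpha$. Then
\[ \lambda_{i+1}-\lambda_1=\delta'd_i\quad(i\in I),\qquad S_I=N\delta'/\alpha . \]
Our aim is to compare $\delta'$ with $\delta$. Let
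\[ D=\operatorname{diag}(d_i),\qquad r=|Dx|,\qquad \theta=Dx/r,\qquad\text{so that}\quad\nabla r=D\theta . \]
The set $\{r=0\}$ has codimension $|I|\ge N$, so $r^{-s}$ is locally integrable for $s<N$.

For sequences $\zeta,\zeta'$ indexed by $I$, with products taken entrywise, define
\[ \av\zeta=\sum_{i\in I}\zeta_i\theta_i^2,\qquad \bar\zeta=\frac1N\sum_{i\in I}\zeta_id_i,\qquad \Cov(\zeta,\zeta')=\av{\zeta\zeta'}-\av\zeta\av{\zeta'} . \]
Both $\av\cdot$ and $\bar{\,\cdot\,}$ are averages, and only the first depends on $x$. By construction $\overline{d^2}=1$, and hence $1/3\le\bar d\le1$. Writing $\zeta\theta$ for the vector $(\zeta_i\theta_i)$, we find by differentiation that
\begin{equation}\label{e:cov}
\zeta\theta\cdot r\nabla\av{\zeta'}=2\Cov(d\zeta,\zeta').
\end{equation}
We will often use $\av\eta^2\le\av{\eta^2}\le3\av{\eta^2/d}$, and the bound $|\Cov(\zeta,\zeta')|\le C\av{\eta^2}$ when $\zeta,\zeta'$ are fixed polynomials in $d$.

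\subsection{Trial functions and a priori bounds}
Choose coordinates by Lemma \ref{l:orth} with $F=f(r)$. For $i\in I$, let $G_i=\sqrt{d_i}\,x_if(r)$. Since $G_iu$ is orthogonal to $u_1,\dots,u_i$, identity \eqref{e:gs} gives
\begin{equation}\label{e:T}
0\le T_i:=\E\big[|\nabla G_i|^2-\delta'd_iG_i^2\big]
=\E\Big[d_if^2+2f\dot f\,d_i\theta_i^2+\dot f^2\av{d^2}\frac{\theta_i^2}{d_i}-\delta'g^2\theta_i^2\Big].
\end{equation}
Let $T=\sum_{i\in I}T_i$. \emph{In the remaining lemmas we assume that $\delta'\ge\delta$.} The next estimate is of Agmon type \cite{Agmon}.

\begin{lem}\label{l:agmon}
We have $\E[e^t]\le C$ and $\E[e^t\theta_i^2]\le Cd_i/N$ for $i\in I$. Consequently,
\begin{equation}\label{e:quad}
\Phi\preceq\av{\eta^2/d}\quad\Longrightarrow\quad\E|\Phi|\le C\eps .
\end{equation}
\end{lem}

\begin{proof}
Let $v\in H^1(\R^n)$ be bounded with compact support. Expanding $\int|\nabla v+\frac N{2r}\theta v|^2\ge0$ and using $\operatorname{div}(\theta/r)=(N-2\av d)/r^2$, we obtain the Hardy inequality
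\[ \int|\nabla v|^2\ge(N^2/4-3N)\int v^2/r^2 . \]
Together with \eqref{e:gs} and $V\ge0$, this gives
\[ \E\big[F^2\big((N^2/4-3N)r^{-2}-\alpha\big)\big]\le\E|\nabla F|^2 . \]
Apply this to $F=r^{-M}$ and to $F=r^{-M}\theta_i=d_ix_ir^{-M-1}$. This is justified by replacing $r$ by $\max(r,s)$ in $F$ and letting $s\to0$, because $\Lambda:=r^{-2M-2}$ is locally integrable. In the two cases, $|\nabla F|^2$ is at most $20M^2\Lambda$ and $(20M^2\theta_i^2+2d_i^2)\Lambda$, respectively. With $K=\Lambda(N^2/4-3N-20M^2-\alpha r^2)$, we get
\[ \E[K]\le0,\qquad \E[K\theta_i^2]\le2d_i^2\,\E[\Lambda]. \]

By Lemma \ref{l:zeros} and $N^2=M^3$,
\[ K\ge M^2\Lambda\big(\tfrac M4(1-r^2)-C(1+r^2)\big). \]
Let $r_1=e^{-t_2/M}$, where $t_2$ is a large absolute constant. For $r\le r_1$, the last factor is at least $1$. For $r\ge r_1$, both $\Lambda(1+r^2)$ and $\Lambda M(r^2-1)$ are at most $C$. Hence $K\ge M^2(\Lambda-C\mathbf 1_{\{r\ge r_1\}})$ everywhere. Also $e^t\le\Lambda+\mathbf 1_{\{r\ge r_1\}}$, and $g^2\ge1/2$ for $r\ge r_1$ by Lemma \ref{l:rad}. It follows that $\E[\Lambda]+\E[e^t]\le C$ and
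\[ X_i:=\E[e^t\theta_i^2]\le C\,\E[g^2\theta_i^2]+Cd_i/N . \]

Since $\delta'\ge\delta\ge N$, \eqref{e:T} and \eqref{e:sizes} give $N\E[g^2\theta_i^2]\le Cd_i+CX_i/d_i$. By Lemma \ref{l:dim}, $Nd_i\ge cn^{1/6}$. Thus $X_i\le Cd_i/N+Cn^{-1/6}X_i$, which proves the second bound. Finally, $\E[e^t\av{\eta^2/d}]\le C\sum_i\eta_i^2/N\le C\eps$.
\end{proof}

\section{Comparison with the radial problem}\label{s:comp}
By \eqref{e:quad}, terms that are quadratic in $\eta$ and have coefficients $\preceq 1$ contribute only $O(\eps)$. In this section we isolate the other terms and remove them by integration by parts.

Let $\Ein$ and $\Eout$ be the parts of $\E$ over $\{r<1\}$ and $\{r>1\}$. Set
\[ m=\av{d^2},\qquad A=m-1,\qquad Z=N(\av d-\bar d). \]
On $\{r<1\}$, define
\[ \xi=\tfrac N2\theta+\psi D\theta,\qquad R=r\nabla u+\xi u,\qquad \mathcal R=\int_{r<1}\big(\kappa|R|^2+kVu^2\big)\,dx . \]
The quantity $\mathcal R$ is nonnegative. It is finite because $\kappa\psi^2$ is bounded near $r=1$.

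\subsection{The basic inequality}
\begin{lem}\label{l:ibp}
Let $\phi\in C^1(0,1]$ satisfy $\phi(1)=0$ and $|\phi|+|\dot\phi|=O(r^{-2})$ as $r\to0$. Let $F$ be a Lipschitz function of $\theta$, and let $\zeta$ be a sequence. Then
\[ -2\int_{r<1}\phi Fu\,\zeta\theta\cdot R\,dx
=\Ein\Big[N\phi F(\bar\zeta-\av\zeta)+(\dot\phi-2\psi\phi)F\av{d\zeta}+\phi\,\zeta\theta\cdot r\nabla F\Big]. \]
\end{lem}

\begin{proof}
Extend $\phi$ by zero and let $W=r\phi F\zeta\theta$. This field is locally Lipschitz away from $\{r=0\}$. Near that set it is $O(r^{-1})$, with derivatives $O(r^{-2})$. So $u^2W\in W^{1,1}(\R^n)$, and its divergence integrates to zero. Now use $r\nabla u=R-\xi u$ together with
\[ \operatorname{div}W=N\bar\zeta\phi F+\dot\phi F\av{d\zeta}+\phi\,\zeta\theta\cdot r\nabla F,\qquad 2\zeta\theta\cdot\xi=N\av\zeta+2\psi\av{d\zeta}. \qedhere\]
\end{proof}

\begin{lem}\label{l:basic}
We have
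\[ T+\mathcal R+(\delta'-\delta)\E[g^2]+b\,\Eout[1]\le\Ein[(h+\kappa)Z]+\tfrac12\E[\omega A]-\Ein[PA]+C\eps . \]
\end{lem}

\begin{proof}
Summing \eqref{e:T} over $I$ gives
\[ T+(\delta'-\delta)\E[g^2]=\E\big[B+2f\dot f\av\eta+\dot f^2(m\av{1/d}-1)\big]. \]
Since $m=1+2\av\eta+\av{\eta^2}$ and $\av{1/d}=1-\av\eta+\av{\eta^2/d}$, both $\av\eta$ and $m\av{1/d}-1$ equal $A/2+O(\av{\eta^2/d})$. By \eqref{e:sizes}, \eqref{e:quad} and \eqref{e:out},
\begin{equation}\label{e:sumT}
T+(\delta'-\delta)\E[g^2]+b\,\Eout[1]\le\Ein[B]+\tfrac12\E[\omega A]+C\eps .
\end{equation}

Next, test the equation for $u$ against $ku$:
\[ \int k|\nabla u|^2+u\nabla k\cdot\nabla u+(V-\alpha)ku^2\,dx=0 . \]
Substitute $r\nabla u=R-\xi u$ and $\nabla k=2r(\kappa\psi-h)D\theta$. This gives
\[ 0=\mathcal R-2\int_{r<1}u\big(\tfrac N2\kappa\theta+hD\theta\big)\cdot R\,dx
+\Ein\big[\tfrac{N^2}4\kappa+Nh\av d+(2h\psi-\kappa\psi^2)m-\alpha k\big]. \]
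Apply Lemma \ref{l:ibp} with $F=1$, once with $(\phi,\zeta)=(\frac N2\kappa,1)$ and once with $(\phi,\zeta)=(h,d)$. By \eqref{e:h}, the middle term, including its factor $-2$, equals
\[ \Ein\big[-N(h+\kappa)\av d-hZ+(\dot h-2\psi h)m\big]. \]
With Lemma \ref{l:adj}, we obtain
\[ 0=\mathcal R+\Ein\big[\tfrac{N^2}4\kappa-N\kappa\av d-hZ+Pm-\alpha k\big]
=\mathcal R+\Ein\big[B-N\kappa\av\eta-hZ+PA\big]. \]
Since $\bar d\le1$, we have $N\av\eta\le Z$. Therefore $\Ein[B]\le-\mathcal R+\Ein[(h+\kappa)Z-PA]$. Insert this in \eqref{e:sumT}.
\end{proof}

\subsection{The linear terms}
The term containing $Z$ is removed with a vector field normal to the level sets of $r$.

\begin{lem}\label{l:Z}
$\Ein[(h+\kappa)Z]\le\frac34\mathcal R+C\eps$.
\end{lem}

\begin{proof}
Let $\chi=\chi(m)=1/\max(m,\frac1{36})$, so that $\chi m\le1$. Apply Lemma \ref{l:ibp} with $\phi=\kappa$, $\zeta=d$ and $F=\chi Z$. By \eqref{e:h},
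\[ \Ein[(h+\kappa)Z\chi m]=-\tfrac12\Ein[\kappa\chi Z^2]+\tfrac12\Ein[\kappa D\theta\cdot r\nabla F]+\int_{r<1}\kappa Fu\,D\theta\cdot R\,dx . \]
By \eqref{e:cov} and $|Z|\le3N$,
\[ D\theta\cdot r\nabla F=2N\chi\Cov(d^2,d)+2Z\chi'(m)\Cov(d^2,d^2)=O(N\av{\eta^2}). \]
As $N\kappa\preceq1$, the second term on the right is $O(\eps)$. For the third, use $|D\theta|^2=m$ and
\[ |Fu\,D\theta\cdot R|\le\tfrac34|R|^2+\tfrac13F^2mu^2\le\tfrac34|R|^2+\tfrac13\chi Z^2u^2 . \]
Thus
\begin{equation}\label{e:Z}
\Ein[(h+\kappa)Z\chi m]\le\tfrac34\mathcal R-\tfrac16\Ein[\kappa\chi Z^2]+C\eps .
\end{equation}

The factor $1-\chi m$ lies in $[0,1]$ and vanishes unless $m<1/36$. In that case $\chi=36$ and $\av d\le\sqrt m<1/6$. Since $\bar d\ge1/3$, we then have $Z\le-N/6$, and \eqref{e:h} gives
\[ (h+\kappa)Z(1-\chi m)\le\tfrac N2\kappa|Z|\le3\kappa Z^2\le\tfrac16\kappa\chi Z^2 . \]
Integrate this and add it to \eqref{e:Z}.
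\end{proof}

The coefficient of $A$ does not vanish at $r=1$, so Lemma \ref{l:ibp} does not apply to it directly. We first subtract its boundary value, using the inequalities $T_i\ge0$. This is the step that needs the exact normalization $\overline{d^2}=1$.

\begin{lem}\label{l:A}
$\frac12\E[\omega A]-\Ein[PA]\le\frac18\mathcal R+\frac12T+b\,\Eout[1]+C\eps$.
\end{lem}

\begin{proof}
Let $\zeta=d^2-1$. Then $\av\zeta=A$, $\bar\zeta=0$ and $|\zeta_i|\le4|\eta_i|\le8$. Put
\[ \Theta=\delta'g^2-\omega,\qquad \tau=\frac{b-1/2}{\delta'+1},\qquad \phi=\frac1N\Big(\frac\omega2-P-\tau\Theta\Big)\quad\text{on } r\le1 . \]
We have $0<\tau\le CN^{-2/3}$. The quantity to be estimated equals
\begin{equation}\label{e:split}
\tau\,\E[\Theta A]+\Ein[N\phi A]+\Eout\big[(\tfrac\omega2-\tau\Theta)A\big].
\end{equation}

For the first term, \eqref{e:T} and $\bar\zeta=0$ give
\[ \sum_{i\in I}\zeta_iT_i=\E\big[2f\dot f\av{d\zeta}+\dot f^2m\av{\zeta/d}-\delta'g^2A\big]. \]
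Here $\av{d\zeta}=A+\av{\eta\zeta}$ and $m\av{\zeta/d}=A+A^2-m\av{\eta\zeta/d}$. Both are $A+O(\av{\eta^2/d})$, so the right side is $-\E[\Theta A]+O(\eps)$. The left side is at most $8T$ in absolute value. Hence $\tau\E[\Theta A]\le\frac12T+C\eps$.

For the second term, note that $\omega(1)=-1$, $P(1)=-b$ and $\Theta(1)=\delta'+1$, so that $\phi(1)=0$. From \eqref{e:sizes} and $\tau\delta'\le b$, we get $\phi_t\preceq N^{-2/3}$. Integration in $t$ gives $\phi\preceq N^{-2/3}\min(t,1)$. Using \eqref{e:sizes} again,
\[ \dot\phi-2\psi\phi\preceq1,\qquad \phi^2/\kappa\preceq1 . \]
Apply Lemma \ref{l:ibp} with $F=1$ and the sequence $\zeta$. Then subtract the same identity with $F=\av{d\zeta}$ and the constant sequence $1$. By \eqref{e:cov}, the result is
\[ \Ein[N\phi A]=2\int_{r<1}\phi u\,(\zeta\theta-\av{d\zeta}\theta)\cdot R\,dx-\Ein\big[(\dot\phi-2\psi\phi)\av{d\zeta}\av\eta+2\phi\Cov(d,d\zeta)\big]. \]
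Each of $|\zeta\theta-\av{d\zeta}\theta|^2$, $\av{d\zeta}\av\eta$ and $\Cov(d,d\zeta)$ is $O(\av{\eta^2})$. The Cauchy--Schwarz inequality and \eqref{e:quad} give
\[ \Ein[N\phi A]\le C\sqrt{\eps\mathcal R}+C\eps\le\tfrac18\mathcal R+C\eps . \]

For the third term, \eqref{e:out} shows that on $r>1$,
\[ 0\le\tau\Theta-\tfrac\omega2=\tau(\delta'+r^{-2})+\tfrac12r^{-2}\le b . \]
Since $A\ge-1$, this term is at most $b\,\Eout[1]$. Add the three bounds.
\end{proof}

\subsection{Proof of the main theorem}
\begin{prop}\label{p:comp}
If $S\ge3$, then $S_I\le S^\star(N)+Cn^{-2}(n-N)$.
\end{prop}

\begin{proof}
We have $S_I-S^\star(N)=N(\delta'-\delta)/\alpha$, so we may assume that $\delta'\ge\delta$. Lemmas \ref{l:basic}, \ref{l:Z} and \ref{l:A} then give
\[ \tfrac12T+\tfrac18\mathcal R+(\delta'-\delta)\E[g^2]\le C\eps . \]
By Lemmas \ref{l:rad} and \ref{l:agmon}, $\E[g^2]=1-\E[k]\ge1-C/N$. Hence $\delta'-\delta\le C\eps$. Finally, $N/\alpha\le C/n$.
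\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $S<3$, then \eqref{e:main} holds for large $n$, because $\sum_i\gamma_i^2\le81/n$ and $S^\star(n)\to4$.

Suppose that $S\ge3$. By Lemma \ref{l:dim}, $S-S_I\le n^{-11/6}(n-N)$. By Lemma \ref{l:zeros} and $n/3\le N\le n$, there is an absolute $c_1>0$ with $S^\star(n)-S^\star(N)\ge c_1n^{-5/3}(n-N)$. For large $n$, Proposition \ref{p:comp} now gives
\begin{equation}\label{e:final}
S^\star(n)-S\ge\big(c_1n^{-5/3}-n^{-11/6}-Cn^{-2}\big)(n-N)\ge\tfrac{c_1}2n^{-5/3}(n-N).
\end{equation}
Since $0\le\gamma_i\le\gamma_*$ for $i\notin I$,
\[ \sum_i(\gamma_i-S/n)^2\le\sum_i(\gamma_i-\gamma_*)^2\le\gamma_*^2\sum_i\eta_i^2\le81\,n^{-2}(n-N). \]
This proves \eqref{e:main}, and with it \eqref{e:ppw}.

Now suppose that $S=S^\star(n)$. By \eqref{e:final}, $N=n$. Hence $d_i=1$ for all $i$, $\delta'=\delta$, and $A=Z=\eps=0$. Lemma \ref{l:basic} gives $\mathcal R=0$ and $\Eout[1]=0$. As $u>0$ in $\Omega$, the domain is contained in the unit ball. In that ball, $R=0$ says that $\nabla\big(u/(r^{-\nu}y)\big)=0$. So $u$ is a positive multiple of the first Dirichlet eigenfunction of the ball. Since $u\in H^1_0(\Omega)$, the part of the ball outside $\Omega$ has capacity zero. Also $\int kVu^2=0$ forces $V=0$ almost everywhere. Conversely, removing a set of capacity zero from a ball does not change its spectrum.
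\end{proof}

\section{Conclusion and discussion}\label{s:disc}
We have shown that, for $n\ge n_0$, the ball maximizes $(\lambda_2+\dots+\lambda_{n+1})/\lambda_1$ among bounded domains carrying bounded nonnegative potentials. The eigenvalues are ordered, so Jensen's inequality extends the result. In the same dimensions, the ball maximizes $\sum_{i=2}^{l+1}\Phi(\lambda_i/\lambda_1)$ for every $l\le n$ and every increasing concave $\Phi$. This includes the product $\lambda_2\cdots\lambda_{n+1}/\lambda_1^n$.

The argument does not reach the dimensions below $n_0$. In \eqref{e:final}, the gain from lowering the dimension exceeds the errors by only a small power of $n$, so tracking our constants would give a very large threshold. Low dimensions would require a much more precise treatment of the terms that we discarded through \eqref{e:quad}. We also do not know whether the factor $n^{1/3}$ in \eqref{e:main} is optimal.

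\appendix
\section{Asymptotics of Bessel zeros}\label{s:app}
\begin{proof}[Proof of Lemma \ref{l:zeros}]
We use two classical facts about $j=j_\nu$ \cite[\S10.21]{DLMF}. The first is the expansion
\[ j=\nu+a\nu^{1/3}+a'\nu^{-1/3}+O(\nu^{-1}),\qquad a=1.8557\ldots, \]
where $a'$ is a constant. It gives the formula for $\alpha$. The second is Watson's formula,
\[ \frac{dj}{d\nu}=2j\int_0^\infty K_0(2j\sinh x)\,e^{-2\nu x}\,dx
=\int_0^\infty K_0(s)\,\frac{e^{-2\nu\operatorname{arsinh}(s/2j)}}{\sqrt{1+s^2/4j^2}}\,ds . \]
Since $\nu\le j$ and $0\le x-\operatorname{arsinh}x\le x^3/6$, the last fraction differs from $e^{-\nu s/j}$ by at most $(s^2+s^3)/j^2$. Hence $dj/d\nu=W(\nu/j)+O(\nu^{-2})$, where
\[ W(x)=\int_0^\infty K_0(s)e^{-xs}\,ds=\int_0^\infty\frac{ds}{x+\cosh s}. \]
This function is smooth near $x=1$, with $W(1)=1$ and $W'(1)=-1/3$. Inserting the expansion of $j$, we find a constant $a''$ such that
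\[ \frac{d}{d\nu}\log j_\nu=\nu^{-1}-\tfrac{2a}3\nu^{-5/3}+a''\nu^{-7/3}+O(\nu^{-3}). \]

Let $L=2\log(j_{\nu+1}/j_\nu)$. Integrating the last formula over $[\nu,\nu+1]$, and taking the difference of its values at the endpoints, we get
\[ L=2\nu^{-1}-\tfrac{4a}3\nu^{-5/3}+O(\nu^{-2}),\qquad \frac{dL}{d\nu}=-2\nu^{-2}+\tfrac{20a}9\nu^{-8/3}+O(\nu^{-3}). \]
The formula for $\delta=\alpha(e^L-1)$ follows. Since $S^\star=(2\nu+2)(e^L-1)$ and $d\nu/dN=1/2$,
\[ \frac{dS^\star}{dN}=e^L-1+(\nu+1)e^L\frac{dL}{d\nu}=\tfrac{8a}9\nu^{-5/3}+O(\nu^{-2}). \qedhere\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{Agmon} S. Agmon, \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}, Princeton University Press, 1982.
\bibitem{Ash99} M. S. Ashbaugh, Isoperimetric and universal inequalities for eigenvalues, arXiv:math/0008087.
\bibitem{Ash02} M. S. Ashbaugh, The universal eigenvalue bounds of Payne--P\'olya--Weinberger, Hile--Protter, and H. C. Yang, \emph{Proc. Indian Acad. Sci. Math. Sci.} 112 (2002), 3--30.
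\bibitem{AB92} M. S. Ashbaugh and R. D. Benguria, A sharp bound for the ratio of the first two eigenvalues of Dirichlet Laplacians and extensions, \emph{Ann. of Math.} 135 (1992), 601--628.
\bibitem{AB93} M. S. Ashbaugh and R. D. Benguria, More bounds on eigenvalue ratios for Dirichlet Laplacians in $n$ dimensions, \emph{SIAM J. Math. Anal.} 24 (1993), 1622--1651.
\bibitem{Brands} J. J. A. M. Brands, Bounds for the ratios of the first three membrane eigenvalues, \emph{Arch. Rational Mech. Anal.} 16 (1964).
\bibitem{CZ} D. Chen and T. Zheng, Bounds for ratios of the membrane eigenvalues, \emph{J. Differential Equations} 250 (2011).
\bibitem{CQ} Q.-M. Cheng and X. Qi, Bounds for eigenvalue ratios of the Laplacian, arXiv:1104.5298.
\bibitem{HP} G. N. Hile and M. H. Protter, Inequalities for eigenvalues of the Laplacian, \emph{Indiana Univ. Math. J.} 29 (1980).
\bibitem{HSZZ} L.-H. Huang, Z. Song, Y. Zhou and W. Zou, On the planar Payne--P\'olya--Weinberger conjecture for ratios of consecutive Dirichlet eigenvalues, arXiv:2611.40467.
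\bibitem{KO} C.-Y. Kao and B. Osting, Extremal spectral gaps for periodic Schr\"odinger operators, arXiv:1805.04210.
\bibitem{LTZ} Y. Li, Q. Tang and H. Zhang, The Ashbaugh--Benguria reciprocal-gap conjecture for Dirichlet eigenvalues, arXiv:2607.01135.
\bibitem{MSZ} J. Mao, H.-J. Sun and L. Zeng, Estimates for ratios of low-order eigenvalues of the Laplacian with Muckenhoupt weights on Euclidean domains, arXiv:2611.02701.
\bibitem{Marc} P. Marcellini, Bounds for the third membrane eigenvalue, \emph{J. Differential Equations} 37 (1980).
\bibitem{DLMF} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.
\bibitem{PPW} L. E. Payne, G. P\'olya and H. F. Weinberger, On the ratio of consecutive eigenvalues, \emph{J. Math. and Phys.} 35 (1956), 289--298.
\bibitem{SZ} Z. Song and R. Zhang, A sharp isoperimetric bound for the ratio of the fifth and fourth eigenvalues of Dirichlet Laplacian, arXiv:2610.31088.
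\bibitem{Wein} H. F. Weinberger, An isoperimetric inequality for the $N$-dimensional free membrane problem, \emph{J. Rational Mech. Anal.} 5 (1956), 633--636.
\end{thebibliography}
\end{document}
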